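\documentclass[11pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\tube}{\mathcal T}
\newcommand{\Hb}{\overline H}
\newcommand{\dv}{\mathrm{div}}
\newcommand{\qed}{\hfill$\square$\medskip}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1.}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{defin}{Definition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title{Invariant tubes are the only obstruction to an effective burning velocity for the curvature G-equation in three dimensional flows without stagnation points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The curvature G-equation
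$$
G_t+\left(1-d\,\dv\left(\frac{DG}{|DG|}\right)\right)_+|DG|+V(x)\cdot DG=0
$$
models a premixed flame with Markstein number $d>0$ in a flow $V$. In three dimensions its effective burning velocity can fail to exist. We identify the obstruction for every $C^1$ periodic incompressible flow without stagnation points. Call a connected, flow invariant, proper open subset of the torus a tube if its boundary has mean curvature at least $1/d$. We prove that a planar flame has a single asymptotic speed $\Hb(p)$ at all points that lie in no closed tube, and that in every large time limit the faster regions are unions of tubes. No tube is dense. Consequently, if one streamline is dense, then the effective burning velocity exists and the equation homogenizes for all flow intensities and all Markstein numbers. This covers all ergodic flows in the class, and a $C^1$ generic flow in the class. The main step shows that a finger of the flame cannot run ahead by becoming ever thinner: the flow conserves the flux through its cross section, and burning restores the flux when the cross section is stretched.
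\end{abstract}

\noindent{\bf AMS Subject Classification:} 35B27, 35D40, 53E10, 76M50, 80A25.

\smallskip
\noindent{\bf Key Words:} Curvature G-equation, effective burning velocity, homogenization, chaotic streamlines, invariant tubes.

\section{Introduction}

In the G-equation model of turbulent combustion \cite{P}, the burnt region at time $t$ is a sublevel set $\{G(\cdot,t)<0\}$. Its boundary is carried by a given fluid velocity $V$, and it advances into the fuel at Markstein's curvature dependent speed \cite{Mar}. The normal velocity is
$$
v_{\vec n}=(1-d\kappa)_++V(x)\cdot\vec n ,
$$
where $\kappa$ is the sum of the principal curvatures and $d>0$ is the Markstein number. The positive part makes burning irreversible. The level set form of this law is the curvature G-equation
\begin{equation}\label{ge}
G_t+\left(1-d\,\dv\left(\frac{DG}{|DG|}\right)\right)_+|DG|+V(x)\cdot DG=0 .
\end{equation}
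Let $V$ be $\Z^n$-periodic and let $G$ be the viscosity solution with $G(x,0)=p\cdot x$. The periodic function
$$
c(x,t)=\frac{p\cdot x-G(x,t)}{t}
$$
is the average speed of the flame up to time $t$, as seen at $x$. If it converges uniformly to a constant as $t\to\infty$, the constant is called the {\it effective burning velocity}.

For $d=0$ the effective burning velocity exists in every periodic incompressible flow \cite{CNS,XY10}. For $d>0$, Gao, Long, Xin and Yu \cite{GLXY} proved existence in the two dimensional cellular flow. The physical dimension is different. Mitake, Mooney, Tran, Xin and Yu \cite{MMTXY} showed that in three dimensional shear flows the effective burning velocity disappears once the intensity passes a threshold. Shear flows do not stir the fluid across streamlines, and both papers ask what happens when the streamlines are chaotic (\cite[Question 3]{GLXY}, \cite[Question 2]{MMTXY}). The second paper also asks whether the failure is generic. To our knowledge, existence at all intensities has not been proved for any chaotic three dimensional flow. We address the following question.

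\medskip
\noindent{\bf Question 1:} {\it Which structures of a three dimensional flow can destroy the effective burning velocity, and do chaotic streamlines restore it?}
\medskip

Throughout the paper we assume that
\begin{equation}\label{ass}
V\in C^1(\R^3,\R^3)\ \text{is $\Z^3$-periodic},\qquad \dv\,V=0,\qquad V(x)\ne0\ \text{for all }x .
\end{equation}
We write $\Phi_s$ for the flow of $V$ and $\T^3=\R^3/\Z^3$. Subsets of $\T^3$ are also regarded as periodic subsets of $\R^3$.

\begin{defin}\label{def:tube}
Let $O$ be an open set. A $C^2$ function $\phi$ is an inner test function for $O$ at $z\notin O$ if $\phi(z)=0$, $D\phi(z)\neq0$, and $\{\phi<0\}\subset O$ near $z$. We say that $O$ has mean curvature at least $1/d$ if $\dv(D\phi/|D\phi|)(z)\ge 1/d$ for all such $z$ and $\phi$.

A {\bf tube} is a nonempty connected open set $\tube\subsetneq\T^3$ that has mean curvature at least $1/d$ and satisfies $\Phi_s\tube=\tube$ for all $s\in\R$.
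\end{defin}

The boundary of a tube is crossed neither by the fluid nor by a flame burning inside. The model is a thin invariant solid torus around a closed streamline. Tubes depend only on $d$ and on the streamlines, so $V$ and $AV$ have the same tubes for every $A>0$. Our main theorem says that they are the only obstruction.

\begin{theo}\label{theo:main}
Assume (\ref{ass}), and let $d>0$ and $p\in\R^3$. There is a number $\Hb(p)$ with the following properties.
\begin{enumerate}
\item[(1)] If $x$ is not in the closure of any tube, then
$$
\lim_{y\to x,\ t\to\infty}c(y,t)=\Hb(p).
$$
\item[(2)] Every sequence $t_j\to\infty$ has a subsequence along which $c(\cdot,t_j)$ converges almost everywhere to a lower semicontinuous function $c_\infty$ with $\min c_\infty=\Hb(p)$. For every $a\ge\Hb(p)$, each component of $\{c_\infty>a\}\subset\T^3$ is a tube.
\end{enumerate}
Moreover, no tube is dense in $\T^3$, and the boundary of a tube has measure zero.
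\end{theo}

When there are no tubes we obtain full homogenization at every intensity $A>0$, together with the growth law in $A$. Consider
\begin{equation}\label{geeps}
\partial_tG_\epsilon+\left(1-d\epsilon\,\dv\left(\frac{DG_\epsilon}{|DG_\epsilon|}\right)\right)_+|DG_\epsilon|+AV\left(\frac x\epsilon\right)\cdot DG_\epsilon=0,\qquad G_\epsilon(\cdot,0)=g .
\end{equation}
Let $c_A$ and $\Hb_A$ denote $c$ and $\Hb$ for the flow $AV$. The largest drift of a streamline in the direction $p$ is
$$
\sigma(p)=\lim_{t\to\infty}\frac1t\max_x\ p\cdot(\Phi_tx-x),
$$
where the limit exists by subadditivity.

\begin{theo}\label{theo:hom}
Assume (\ref{ass}), let $d>0$, and suppose that there is no tube. Then the following hold for every $A>0$.
\begin{enumerate}
\item[(1)] For every $p$, $c_A(\cdot,t)\to\Hb_A(p)$ uniformly as $t\to\infty$. The function $\Hb_A$ is continuous and positively homogeneous of degree one.
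\item[(2)] For every bounded uniformly continuous $g$, the solution of (\ref{geeps}) converges locally uniformly, as $\epsilon\to0$, to the viscosity solution of $\overline G_t+\Hb_A(D\overline G)=0$, $\overline G(\cdot,0)=g$.
\item[(3)] $\Hb_A(p)\ge A\sigma(p)$, and $\Hb_A(p)/A\to\sigma(p)$ as $A\to\infty$.
\item[(4)] $\Hb_A(p)>0$ if $p\neq0$ and $\int_{\T^3}V\cdot p\,dx\ge0$.
\end{enumerate}
\end{theo}

\begin{cor}\label{cor:chaos}
Assume (\ref{ass}). If some streamline is dense in $\T^3$, in particular if the flow is ergodic, then the conclusions of Theorem \ref{theo:hom} hold for all $d>0$ and all $A>0$. This is the case for a residual set of fields satisfying (\ref{ass}), in the $C^1$ topology.
\end{cor}

\begin{rmk}
Tubes are a real obstruction. In a shear flow $(0,0,Af(x_1,x_2))$, every thin vertical cylinder is a tube. Adding a constant to $f$ only adds a multiple of $t$ to $G$, so the counterexamples of \cite{MMTXY} can be chosen to satisfy (\ref{ass}). Corollary \ref{cor:chaos} shows that their failure of homogenization is not $C^1$ generic in this class.
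\end{rmk}

\begin{rmk}
Assumption (\ref{ass}) involves no smallness. It holds whenever the mean flow exceeds the fluctuations. Up to rescaling the period, it also holds for the ABC flow
$$
(a\sin x_3+c\cos x_2,\ b\sin x_1+a\cos x_3,\ c\sin x_2+b\cos x_1)
$$
when $a^2>b^2+c^2$, so Theorem \ref{theo:main} applies to these flows. There are also $C^\infty$ ergodic flows of mean zero in the class. The two-torus carries a smooth metric with ergodic geodesic flow \cite{BD,DP}. Its unit tangent bundle is $\T^3$, and Moser's theorem \cite{Mo} turns the Liouville measure into Lebesgue measure. The mean vanishes because the flux form of a geodesic flow is exact.
\end{rmk}

\begin{rmk}
We do not treat flows with stagnation points. These can split a bundle of streamlines, and our flux estimate then breaks down. Inside tubes we prove convergence only along subsequences. Our error term is $o(t)$, whereas \cite{GLXY} obtains $O(1)$ for the cellular flow. Finally, we make no claim of genericity in smoother topologies, where KAM theory suggests that tubes can be robust. In that situation Theorem \ref{theo:main} is the relevant statement.
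\end{rmk}

The idea of the proof is as follows. The slowest and the fastest part of the flame each have a speed, by subadditivity. If the fast part occupies an open set in the large time limit, we show that this set consists of tubes. The danger is a fast finger that follows an exceptional streamline and becomes so thin that it is invisible in the limit. Such a finger cannot burn sideways, because its curvature is large. We exclude it by following the flux of $V$ through its cross section. While the cross section is small, the finger is essentially transported, and the flux is conserved. When the cross section is stretched, the finger becomes a sheet. In three dimensions a sheet separates space, and this forces it to thicken.

\medskip
{\bf $\bullet$ Other works.} The survey \cite{XYR} describes the G-equation models and their open problems. For the strain G-equation, \cite{Cap} shows failure of homogenization in cellular flows. For the law $v_{\vec n}=a(x)-\kappa$, homogenization holds under a coercivity condition \cite{LS}, and for all positive $a$ in the plane \cite{CM,Fe}. Fingers can destroy it in three dimensions \cite{CM}. We take the point of view of head and tail speeds from Gao and Kim \cite{GK}. The use of planar topology is in the spirit of \cite{CM,Fe}, although here it is applied to cross sections of the flow. Lemma \ref{lem:gap} is a local form of the avoidance principle for mean curvature flow. The passage from planar data to general data is of a known type \cite{BS,CM,GK,J}; we include a short proof because we have no correctors. The limit in Theorem \ref{theo:hom}(3) is the same as for $d=0$ \cite{XY14}. The game representation of \cite{GLXY} is not used.

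\medskip
{\bf $\bullet$ Outline of the paper.} Section 2 collects facts about viscosity solutions and sets up coordinates along the flow. Section 3 proves Theorem \ref{theo:main}. Section 4 proves Theorem \ref{theo:hom} and Corollary \ref{cor:chaos}. Two local lemmas about subsolutions are proved in the Appendix.

\section{Preliminary}

\subsection{Viscosity solutions and comparison principle}

For $q\ne0$ and a symmetric matrix $X$, let
$$
F(X,q)=\left(|q|-d\left(\mathrm{tr}X-\frac{q\cdot Xq}{|q|^2}\right)\right)_+ .
$$
Then (\ref{ge}) reads $G_t+F(D^2G,DG)+V\cdot DG=0$. At $q=0$ one uses the semicontinuous envelopes of $F$, both of which vanish at $(0,0)$. The operator is geometric: $F(D^2\chi(u),D\chi(u))=\chi'(u)F(D^2u,Du)$ when $\chi'>0$. We freely use the stability of subsolutions and supersolutions under half-relaxed limits \cite{CIL}, and the following result (\cite[Theorem 3.3]{CM}, \cite[Theorem 2.1]{GLXY}).

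\begin{theo}\label{theo:comp}
Let $G_1$ be an upper semicontinuous subsolution and $G_2$ a lower semicontinuous supersolution of (\ref{ge}). If they attain uniformly continuous initial data $g_1\le g_2$ locally uniformly, then $G_1\le G_2$.
\end{theo}

The case $p=0$ of Theorem \ref{theo:main} is trivial, so by homogeneity we take $|p|=1$ in Sections 2 and 3. Set $M=1+\max|V|$ and $L=\max|DV|$. Comparison with $p\cdot x\pm Mt$ and with time translates of $G$ gives
\begin{equation}\label{lip}
|G(x,t+s)-G(x,t)|\le Ms\qquad(s,t\ge0).
\end{equation}
Since $F\ge0$, a subsolution is also a subsolution of the transport equation, so it does not increase along trajectories:
\begin{equation}\label{transport}
G(\Phi_sx,t+s)\le G(x,t)\qquad(s,t\ge0).
\end{equation}
Together these give an inequality at a fixed time, which relies on the flow being steady:
\begin{equation}\label{down}
G(\Phi_sx,t)\le G(x,t)+Ms\qquad(s,t\ge0).
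\end{equation}
Also, for each $t>0$ the function $U=G(\cdot,t)$ is a viscosity subsolution of
\begin{equation}\label{stat}
F(D^2U,DU)+V\cdot DU\le M .
\end{equation}
To see this, add a penalty $(s-t)^2/\lambda$ to a test function, bound its time derivative at the maximum point by (\ref{lip}), and let $\lambda\to0$.

By comparison, $t\mapsto\max_x(G(x,t)-p\cdot x)$ is subadditive, and the minimum is superadditive. Hence the following limits exist, and the first one is our definition of $\Hb(p)$:
\begin{equation}\label{tail}
\Hb(p)=\lim_{t\to\infty}\min c(\cdot,t)=\sup_{t>0}\min c(\cdot,t),\qquad
\lim_{t\to\infty}\max c(\cdot,t)=\inf_{t>0}\max c(\cdot,t).
\end{equation}

\subsection{Flow boxes and flux}

We write $B_r$ for the open disc of radius $r$ centered at $0\in\R^2$, and $N_\eta(E)$ for the open $\eta$-neighborhood of $E$. A continuum is a compact connected set.

For $x\in\R^3$, identify the plane $V(x)^\perp$ isometrically with $\R^2$. Let $k(x)$ be the curvature vector of the streamline through $x$, that is, the projection of $DV(x)V(x)/|V(x)|^2$ onto $V(x)^\perp$. The {\it flow box} at $x$ is the $C^1$ map
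$$
\Psi_x(y,s)=\Phi_s\left(x+y-\tfrac12|y|^2k(x)\right),\qquad y\in V(x)^\perp,\ s\in\R .
$$
By (\ref{ass}) and compactness, there are $r_0,h>0$ and $C_0\geq 1$, independent of $x$, such that $\Psi_x$ is a $C_0$-bi-Lipschitz diffeomorphism of $B_{r_0}\times(-5h,5h)$ onto an open set of diameter less than $1$. Since $\Phi_s$ preserves volume, the Jacobian $J_x(y)=|\det D\Psi_x(y,s)|$ does not depend on $s$. We may assume that $C_0^{-1}\le J_x\le C_0$. The {\it flux} of $E\subset B_{r_0}$ is $\int_EJ_x\,dy$.

\begin{lem}\label{lem:hol}
Let $\tau\ge0$ and $r<r_0$. Suppose that for all $y\in\overline B_r$ we can write
$$
\Phi_\tau\Psi_{x'}(y,0)=\Psi_x(\Theta(y),\vartheta(y))\quad\text{with } |\Theta(y)|<r_0,\ |\vartheta(y)|<2h .
$$
Then $\Theta$ is a diffeomorphism onto its image, and it preserves flux.
\end{lem}

Proof: If $\Theta(y)=\Theta(y')$, then $\Psi_{x'}(y,0)=\Psi_{x'}(y',\vartheta(y)-\vartheta(y'))$, so $y=y'$. In the two flow boxes, the volume preserving map $\Phi_\tau$ is $(y,s)\mapsto(\Theta(y),s+\vartheta(y))$. Hence $J_x(\Theta)|\det D\Theta|=J_{x'}$. \qed

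The quadratic term in $\Psi_x$ makes the stream surfaces over straight lines almost minimal.

\begin{lem}\label{lem:flat}
After decreasing $r_0$, there is $R\ge4r_0$ with the following property. Let $x\in\R^3$, $y_0\in B_{r_0}$, and $o\in\R^2$ with $|y_0-o|\ge R/2$. Then the set
$$
\{\Psi_x(y,s):\ y\in B_{r_0},\ |y-o|<|y_0-o|,\ |s|<h\}
$$
has an inner test function $\phi$ at $z_0=\Psi_x(y_0,0)$ with $\dv(D\phi/|D\phi|)(z_0)<1/d$.
\end{lem}

Proof: Uniformly in $z$, we have $\Phi_sz=z+sV(z)+\frac12s^2DV(z)V(z)+o(s^2)$. Since $V$ is $C^1$, the map $\Psi_x$ therefore has a second order Taylor expansion at each point $(y_0,0)$, with coefficients that depend continuously on $x$ and $y_0$. The same is true of its inverse at $z_0$. Let $Y$ be the $y$-component of $\Psi_x^{-1}$ and $\hat Y$ its second order Taylor polynomial at $z_0$. For every $\theta>0$,
$$
\phi(z)=|\hat Y(z)-o|-|y_0-o|+\theta|z-z_0|^2
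$$
is an inner test function. Let $a=(y_0-o)/|y_0-o|$. When $r_0$, $1/R$ and $\theta$ are small, the mean curvature of $\{\phi=0\}$ at $z_0$ is uniformly close to that of the surface $\{a\cdot Y=0\}$ at $x$, computed from its second order expansion. This surface is
$$
\Psi_x(\tau a^\perp,s)=x+\tau a^\perp+sV-\tfrac12\tau^2k+s\tau\,DV a^\perp+\tfrac12s^2DV\,V+o(\tau^2+s^2),
$$
with all coefficients evaluated at $x$. Its normal at $x$ is $a$, and the tangent vectors $a^\perp$ and $V$ are orthogonal. So its mean curvature is $\pm(-a\cdot k+a\cdot DV\,V/|V|^2)=0$. \qed

The constants $r_0,h,C_0,R$ are fixed from now on.

\section{Proof of Theorem \ref{theo:main}}

\subsection{Burnt sheets thicken}

Two unburnt regions cannot be close to each other while separated by a burnt sheet, because the sheet would burn on at least one side. The precise statement is proved in the Appendix.

\begin{lem}\label{lem:gap}
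For every $\rho\in(0,1]$ there is $\eta_0\in(0,\rho)$, depending only on $\rho,d,M,L$, with the following property. Let $U$ be a continuous subsolution of (\ref{stat}). If $|x_1-x_2|\le\eta_0$ and $U(x_1),U(x_2)\ge1$, then $x_1$ and $x_2$ lie in the same component of $\{x:\ U(x)>0,\ |x-x_1|<\rho\}$.
\end{lem}

In the next lemma it is important that the loss of level, $2Mh+1$, does not depend on the scales $\alpha$ and $\beta$.

\begin{lem}\label{lem:thick}
Given $0<\alpha<\beta\le r_0/4$, there is $\eta=\eta(\alpha,\beta)>0$ with the following property. Let $x\in\R^3$, $t>0$, $s\in[0,2h]$, and let $\Gamma\subset B_{r_0}$ be a continuum with
$$
0\in\Gamma,\qquad\Gamma\not\subset B_{2\beta},\qquad G(\Psi_x(y,s),t)\le\ell\ \text{ for } y\in\Gamma .
$$
Let $W$ be the component containing $0$ of
$$
\{y\in B_{3\beta}:\ G(\Psi_x(y,s+h),t)<\ell+2Mh+1\}.
$$
Then $W\supset N_\eta(\Gamma')$ for some continuum $\Gamma'$ that meets both $\partial B_\alpha$ and $\partial B_\beta$.
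\end{lem}

Proof: Passing to a subcontinuum, we may assume that $\Gamma\subset\overline B_{2\beta}$ joins $0$ to $\partial B_{2\beta}$. Let $U=G(\cdot,t)-\ell-2Mh$. By (\ref{down}),
\begin{equation}\label{sheet}
U\le0\quad\text{on }\Psi_x(\Gamma\times[s,s+2h]).
\end{equation}
In particular $\Gamma\subset W$. Choose $\rho>0$ so small that, for $|y|\le3\beta$, the ball of radius $\rho$ about $\Psi_x(y,s+h)$ lies in $\Psi_x(B_{r_0}\times(s,s+2h))$ and projects onto a set of diameter at most $\alpha/8$ in the $y$-plane. Let $\eta=\min\{\alpha/100,\ \eta_0/(3C_0)\}$, with $\eta_0=\eta_0(\rho)$ from Lemma \ref{lem:gap}.

It suffices to show that the compact set
$$
E=\{y:\ \alpha\le|y|\le\beta,\ \mathrm{dist}(y,\R^2\setminus W)\ge\eta\}
$$
contains a continuum meeting both circles. Suppose that it does not. Then $E=E_1\cup E_2$, where $E_1,E_2$ are compact and $E_1\cup\overline B_\alpha$ is disjoint from $E_2\cup\{|y|\ge\beta\}$. Cover the first set by small grid squares. One of the boundary cycles of their union is a closed polygon $\gamma$ in $\{\alpha<|y|<\beta\}\setminus E$ with nonzero winding number about $0$.

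Subdivide $\gamma$ into segments of length at most $\eta$. Move each vertex by at most $\eta$ to a point outside $W$. The sides of the new polygon have length at most $3\eta$. If a side meets $W$, let $a$ and $b$ be its first and last points in $\overline W$. They belong to $\partial W\cap B_{3\beta}$, so $U=1$ at $\Psi_x(a,s+h)$ and $\Psi_x(b,s+h)$. By Lemma \ref{lem:gap}, these two points are joined by a path in $\{U>0\}$ within distance $\rho$ of the first. By (\ref{sheet}), the projection of this path to the $y$-plane avoids $\Gamma$. Replace the segment $[a,b]$ by this projection.

The result is a closed curve that avoids $\Gamma$ and is uniformly within $\alpha/2$ of $\gamma$. So it lies in $B_{2\beta}$ and has nonzero winding number about $0$. This is impossible, since $\Gamma$ connects $0$ to $\partial B_{2\beta}$. \qed

\subsection{Fingers of the flame do not become thin}

We first show that burning cannot advance along a thin finger. Every thin piece of the burnt region therefore contains fluid that was burnt long before.

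\begin{lem}\label{lem:thin}
For every $T>0$ there is $\beta_T\in(0,r_0/4]$ such that the following holds for $0<\beta\le\beta_T$, $x\in\R^3$ and $t\ge0$. Let
$$
\ell=G(x,t+T),\qquad Q=\Psi_x(\overline B_{2\beta}\times[-h,h]),
$$
and let $\Omega$ be the component containing $x$ of $\{z\in Q:\ G(z,t+T)<\ell+1\}$. If $\overline\Omega$ does not meet $\Psi_x(\partial B_{2\beta}\times[-h,h])$, then $G(\Phi_{-T}z,t)<\ell+1$ for some $z\in\overline\Omega$.
\end{lem}

Proof: We argue by contradiction, using a barrier on the compact set
$$
\mathcal D=\{(\Phi_{s-T}z,s):\ z\in\overline\Omega,\ 0\le s\le T\}.
$$
By assumption, $G(w,t+s)\ge\ell+1$ at the points $(w,s)\in\mathcal D$ with $s=0$. A point $z\in\partial\Omega$ either lies on one of the two end faces of $Q$ or satisfies $G(z,t+T)=\ell+1$. In the second case, (\ref{transport}) gives $G(\Phi_{s-T}z,t+s)\ge\ell+1$ for all $s\in[0,T]$.

We cover the end faces by two small moving balls. Set
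$$
\gamma_\pm(s)=\Phi_{s-T}\Psi_x(0,\pm h),\qquad \zeta_\pm(w,s)=e^{-Ls}|w-\gamma_\pm(s)| .
$$
Then $\partial_s\zeta_\pm+V\cdot D\zeta_\pm\le0$. Choose $\rho>0$ with $2\rho e^{LT}\le\min\{d,\ e^{-LT}h/(2C_0)\}$. For $s\in[0,T]$, the two balls $\{\zeta_\pm(\cdot,s)\le2\rho\}$ are disjoint and have radius at most $d$. At $s=T$ they do not contain $x$. If $2C_0\beta_Te^{LT}\le\rho$, the images of the end faces under $\Phi_{s-T}$ lie in $\{\zeta_\pm(\cdot,s)\le\rho\}$.

Let $\chi$ be smooth and nondecreasing, equal to $-N$ on $[0,\rho]$ and to $1$ on $[2\rho,\infty)$. Put
$$
b=\ell+\chi(\min\{\zeta_+,\zeta_-\}).
$$
Where $\chi'>0$, the level sets of $b$ are spheres of radius at most $d$, so $F(D^2b,Db)=0$. Where $\chi'=0$, the first and second derivatives of $b$ vanish. Hence $b$ is a classical subsolution of (\ref{ge}). For $N$ large, $b(w,s)\le G(w,t+s)$ on the bottom and the lateral boundary of $\mathcal D$.

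For $\theta>0$, the function $G(w,t+s)-b(w,s)+\theta/(T-s)$ has no interior minimum, because $G$ is a supersolution. Letting $\theta\to0$, we get $b\le G(\cdot,t+\cdot)$ on $\mathcal D$. At $(x,T)$ this reads $\ell+1\le\ell$, which is absurd. \qed

The following estimate is the heart of the proof. Up to an arbitrarily small loss of speed, each point of the flame is attached to a burnt cross section whose flux is bounded below uniformly in time.

\begin{prop}\label{prop:fat}
For every $\delta>0$ there are $\beta\in(0,r_0/4]$, $m>0$ and $C_\delta>2Mh$ with the following property. For all $x\in\R^3$ and $t\ge0$, the component $P(x,t)$ containing $0$ of
$$
\{y\in B_{3\beta}:\ G(\Psi_x(y,2h),t)<G(x,t)+\delta t+C_\delta\}
$$
has flux at least $m$.
\end{prop}

Proof: The set contains $0$ by (\ref{down}). Choose $T\ge3h$ with
\begin{equation}\label{chooseT}
\delta T\ge2+5Mh .
\end{equation}
Then choose $\beta\le\beta_T$ so small that Lemma \ref{lem:hol} applies with $\tau=T$, $r=3\beta$ and $x'=\Phi_{-T}z$, for every $x$ and every $z\in\Psi_x(\overline B_{2\beta}\times[-h,h])$. This is possible because $\Phi_T\Psi_{x'}(\overline B_{3\beta}\times\{0\})$ lies within distance $3C_0\beta e^{LT}$ of $z$. Let
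$$
\eta=\eta(\beta/2,\beta),\qquad m=\pi\eta^2/C_0,\qquad C_\delta=2MT+1 .
$$
Every disc of radius $\eta$ in $B_{r_0}$ has flux at least $m$. For $t\le T$, (\ref{lip}) gives $P(x,t)=B_{3\beta}$, so the claim holds. We assume it for all points at time $t$ and prove it at $(x,t+T)$.

\step{1} Let $\ell$, $Q$ and $\Omega$ be as in Lemma \ref{lem:thin}, and put $\ell'=\ell+\delta t+C_\delta+1+3Mh$. We construct a continuum $E\subset B_{r_0}$ containing $0$ such that
\begin{equation}\label{E}
G(\Psi_x(y,h),t+T)\le\ell'\quad\text{for }y\in E,
\end{equation}
and such that either $E\not\subset B_{2\beta}$ or $E$ has flux at least $m$.

Let $\Gamma$ be the projection of $\overline\Omega$ to the $y$-plane. It is a continuum containing $0$, and it satisfies (\ref{E}) by (\ref{down}). If $\Gamma\not\subset B_{2\beta}$, take $E=\Gamma$.

Otherwise Lemma \ref{lem:thin} provides $z\in\overline\Omega$ such that $x'=\Phi_{-T}z$ satisfies $G(x',t)<\ell+1$. Let $\Theta,\vartheta$ be given by Lemma \ref{lem:hol}. By the induction hypothesis, the continuum $E'=\Theta(\overline{P(x',t)})$ has flux at least $m$. It contains $\Theta(0)$, which is the projection of $z$ and so belongs to $\Gamma$. For $y\in\overline{P(x',t)}$ we have
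$$
\Psi_x(\Theta(y),h)=\Phi_{\tau}\Psi_{x'}(y,2h),\qquad \tau=T-h-\vartheta(y)\in[T-3h,\,T+h].
$$
Since $\tau\ge0$, (\ref{lip}) and (\ref{transport}) give
$$
G(\Psi_x(\Theta(y),h),t+T)\le G(\Psi_{x'}(y,2h),t)+3Mh\le\ell' .
$$
So $E=\Gamma\cup E'$ has the required properties.

\step{2} Suppose that $E\subset B_{2\beta}$, so that $E$ has flux at least $m$. By (\ref{down}) and (\ref{chooseT}),
$$
G(\Psi_x(y,2h),t+T)\le\ell'+Mh<\ell+\delta(t+T)+C_\delta\quad\text{for } y\in E .
$$
Hence $E\subset P(x,t+T)$.

Suppose instead that $E\not\subset B_{2\beta}$. Apply Lemma \ref{lem:thick} to $E$ with $s=h$, level $\ell'$ and $\alpha=\beta/2$. By (\ref{chooseT}), $\ell'+2Mh+1\le\ell+\delta(t+T)+C_\delta$. So the set $W$ of that lemma lies in $P(x,t+T)$, and it contains a disc of radius $\eta$.

In both cases $P(x,t+T)$ has flux at least $m$. \qed

\subsection{Structure of tubes}

The sets that arise from large time limits are at first only forward invariant. The next lemma, proved in the Appendix, upgrades this to invariance.

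\begin{lem}\label{lem:inv}
Let $O\subset\R^3$ be open, with $\Phi_sO\subset O$ and $|O\setminus\Phi_sO|=0$ for all $s\ge0$. Suppose that
\begin{equation}\label{settest}
F(D^2\phi(z),D\phi(z))+V(z)\cdot D\phi(z)\le0
\end{equation}
for every inner test function $\phi$ for $O$ at every $z\notin O$. Then $O$ is invariant and has mean curvature at least $1/d$.
\end{lem}

Condition (\ref{settest}) holds for $O=\{w<a\}$ whenever $w$ is an upper semicontinuous subsolution of $F(D^2w,Dw)+V\cdot Dw\le0$. Indeed, as in \cite{BSS}, the indicator of $\{w\ge a\}$ is the upper half-relaxed limit of the subsolutions $\frac12+\frac1\pi\arctan(n(w-a)+\sqrt n)$. It is therefore a subsolution, and $1+\phi$ touches it from above at $z$.

For an invariant open set $O$, write $O_x=\{y\in B_{r_0}:\ \Psi_x(y,0)\in O\}$ for its cross section. For distinct $a,b\in \overline B_{r_0}$, the {\it lens} $\Lambda(a,b)$ is the intersection of the two open discs of radius $R$ whose boundaries pass through $a$ and $b$. It contains the open segment from $a$ to $b$ and has area at least $|a-b|^3/(8R)$. Since $R>r_0$, its closure lies in $B_{r_0}$ when $a,b\in B_{r_0}$.

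\begin{lem}\label{lem:lens}
Let $O$ be an invariant open set with mean curvature at least $1/d$, and let $P$ be a component of $O_x$. Then $\Lambda(a,b)\subset P$ for all distinct $a,b\in\overline P$. In particular, $P$ is convex, $|P|\ge(\mathrm{diam}\,P)^3/(8R)$, and the closures of two different components share at most one point.
\end{lem}

Proof: By approximation it suffices to treat $a,b\in P$, and then it suffices to show that $\Lambda(a,b)\subset O_x$. Join $a$ to $b$ by a path $\Gamma$ in $P$, and suppose that $y_1\in\Lambda(a,b)\setminus O_x$. Close up $\Gamma$ with either of the two arcs that bound the lens. The two resulting winding numbers about $y_1$ differ by one. So for one of these arcs, say $\gamma$, the point $y_1$ lies in a bounded component $\Omega$ of $\R^2\setminus(\Gamma\cup\gamma)$. Note that $\overline\Omega\subset B_{r_0}$.

Let $o$ be the center of the circle containing $\gamma$, and let $y_0$ minimize $|y-o|$ on the compact set $\overline\Omega\setminus O_x$. Then $R/2\le|y_0-o|\le|y_1-o|<R$. Thus $y_0\notin\Gamma\cup\gamma$, so $y_0\in\Omega$. Near $y_0$, the disc $\{|y-o|<|y_0-o|\}$ is therefore contained in $O_x$. By invariance, Lemma \ref{lem:flat} gives an inner test function for $O$ at $\Psi_x(y_0,0)\notin O$ with mean curvature less than $1/d$. This is a contradiction. \qed

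\begin{lem}\label{lem:tube}
There is $r_2>0$ such that, for every tube $\tube$ and every $x$, only finitely many components of $\tube_x$ meet $B_{r_2}$. Moreover, $|\partial\tube|=0$ and $\tube$ is not dense.
\end{lem}

Proof: Choose $r_1>0$ so small that Lemma \ref{lem:hol} applies with $\tau=0$ and $r=3r_1$ whenever $|x-x'|\le r_1$. By Lemma \ref{lem:lens}, there is $m_1>0$ such that every component $P$ of $\tube_x$ that meets $B_{r_1}$ and has flux less than $m_1$ satisfies $\overline P\subset B_{2r_1}$. For such a component, $\partial P$ is disjoint from $\tube_x$. By invariance, if $|x-x'|\le r_1$, projection along streamlines maps $P$ onto a component of $\tube_{x'}$ with the same flux.

For $x\in\tube$, let $\mu(x)$ be the flux of the component of $\tube_x$ containing $0$. By the previous paragraph, if $x'$ is close enough to $x$ and one of $\mu(x),\mu(x')$ is less than $m_1$, then they are equal. So $\min\{\mu,m_1\}$ is locally constant on the connected set $\tube$, and it equals a constant $m_0>0$.

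Now let $x$ be arbitrary and $r_2=r_1/C_0$. Suppose that a component $P$ of $\tube_x$ contains a point $y\in B_{r_2}$. Taking $x'=\Psi_x(y,0)$, we see that the flux of $P$ is at least $m_1$ or equals $\mu(x')$. In either case it is at least $m_0$. Hence there are finitely many such components $P_1,\dots,P_N$. They are convex, so $|\partial\tube|=0$.

Finally take $x\in\partial\tube$, so that $0\in\partial P_1$ after relabeling. The set $\partial P_1\cap B_{r_2}$ is infinite, and each of $\overline P_2,\dots,\overline P_N$ contains at most one of its points. Choose a point of this set that lies in none of them. Near this point, the exterior of the convex set $P_1$ is a nonempty open set disjoint from $\tube_x$. By invariance, $\tube$ misses an open subset of $\T^3$. \qed

\subsection{Passing to the limit}

{\bf Proof of Theorem \ref{theo:main}.} The last assertion is contained in Lemma \ref{lem:tube}. Let $t_j\to\infty$. Since $|c|\le M$, we may pass to a subsequence such that
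\begin{equation}\label{balls}
\min_Bc(\cdot,t_j)\ \text{ converges for every closed ball $B$ with rational center and radius.}
\end{equation}
Define
$$
\underline c(x)=\liminf_{y\to x,\ j\to\infty}c(y,t_j),\qquad \overline c(x)=\limsup_{y\to x,\ j\to\infty}c(y,t_j),\qquad O^a=\{\underline c>a\}.
$$
By (\ref{tail}), $\min\underline c=\Hb(p)$.

\step{1} {\it For $a\ge\Hb(p)$, each component of $O^a\subset\T^3$ is a tube.}

The function $w=-\underline c$ is the upper half-relaxed limit of $G(\cdot,t_j)/t_j$. By (\ref{stat}), it is a subsolution of $F(D^2w,Dw)+V\cdot Dw\le0$, so $O^a$ satisfies (\ref{settest}). By (\ref{down}), $\Phi_sO^a\subset O^a$ for $s\ge0$. These two sets have the same volume in $\T^3$, so their difference is null. Lemma \ref{lem:inv} shows that $O^a$ is invariant and has mean curvature at least $1/d$. Its components inherit both properties, and $O^a\ne\T^3$.

\step{2} {\it If $\overline c(x)>a\ge\Hb(p)$, then $x$ lies in the closure of a component of $O^a$.}

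Choose $\delta>0$ and, along a further subsequence, points $x_j\to x$ with $c(x_j,t_j)\ge a+2\delta$. Identify the planes $V(x_j)^\perp$ with $\R^2$ in such a way that $\Psi_{x_j}\to\Psi_x$. Let $m$ and $C_\delta$ be given by Proposition \ref{prop:fat}, and choose $\beta'\le r_0/4$ with $4\pi C_0\beta'^2<m$. The connected open set $P(x_j,t_j)$ has flux at least $m$, so it contains a path from $0$ that leaves $B_{2\beta'}$.

Fix $\alpha\in(0,\beta'/2)$ and let $\eta=\eta(\alpha,\beta')$. Apply Lemma \ref{lem:thick} to this path with $s=2h$, and then apply (\ref{down}). We obtain continua $\Gamma_j$ that meet $\partial B_\alpha$ and $\partial B_{\beta'}$, with $N_\eta(\Gamma_j)\subset B_{3\beta'}$ and
$$
G(\cdot,t_j)\le G(x_j,t_j)+\delta t_j+C_\delta+3Mh+1\quad\text{on }\Psi_{x_j}\big(N_\eta(\Gamma_j)\times[3h,4h]\big).
$$
On these sets $c(\cdot,t_j)\ge a+\delta-o(1)$. Along a subsequence, $\Gamma_j$ converges in the Hausdorff distance to a continuum $\Gamma$ that meets both circles. Every closed ball in the open set $\Psi_x(N_\eta(\Gamma)\times(3h,4h))$ is eventually contained in the sets above. By (\ref{balls}), the lower bound on rational balls holds along the whole sequence that defines $\underline c$. Hence $\underline c\ge a+\delta$ on this open set, and invariance gives $\Gamma\subset(O^a)_x$.

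We have shown that, for every small $\alpha$, some component of $(O^a)_x$ meets $\overline B_\alpha$ and has diameter at least $\beta'/2$. By the area bound in Lemma \ref{lem:lens}, only finitely many components have such a diameter. So one of them has $0$ in its closure. Its image under $\Psi_x(\cdot,0)$ is connected and lies in a single component of $O^a$. This proves the claim.

\step{3} Suppose that $\overline c(x)>\underline c(x)$, and choose a rational number $a$ strictly between them. By Step 2, $x$ lies on the boundary of one of the countably many tubes that make up $O^a$. By Lemma \ref{lem:tube}, $\overline c=\underline c$ almost everywhere. This proves (2) with $c_\infty=\underline c$.

If the limit in (1) fails at $x$, then by (\ref{tail}) there are $x_j\to x$ and $t_j\to\infty$ with $\lim c(x_j,t_j)>\Hb(p)$. Steps 1 and 2 with $a=\Hb(p)$ show that $x$ lies in the closure of a tube. This proves (1). \qed

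\section{Homogenization in flows without tubes}

{\bf Proof of Theorem \ref{theo:hom}.} Since $V$ and $AV$ have the same tubes, we take $A=1$ except in Step 3.

\step{1} Theorem \ref{theo:main}(1) and the compactness of $\T^3$ give uniform convergence of $c(\cdot,t)$ to $\Hb(p)$. By (\ref{tail}),
\begin{equation}\label{supinf}
\Hb(p)=\sup_{t>0}\min c(\cdot,t)=\inf_{t>0}\max c(\cdot,t).
\end{equation}
For fixed $t$, stability and comparison show that $c(\cdot,t)$ depends continuously on $p$ in the uniform norm. So $\Hb$ is both lower and upper semicontinuous. It is homogeneous because the equation is geometric. This proves (1).

\step{2} For $\theta>0$, choose a smooth $g_\theta$ with bounded derivatives and $|g-g_\theta|\le\theta$. The functions $g_\theta\pm(\theta+C_\theta t)$ are barriers for (\ref{geeps}), uniformly in $\epsilon\le1$. So the half-relaxed limits of $G_\epsilon$ are bounded and attain $g$ uniformly. By comparison for the effective equation, it suffices to show that the upper limit $G^*$ is a subsolution and the lower limit is a supersolution. The two arguments are symmetric, and we give the first.

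Let $G^*-\phi$ have a strict local maximum at $(x_0,t_0)$ with $t_0>0$. Put $p=D\phi(x_0,t_0)$ and $\tau=\phi_t(x_0,t_0)$. Along a sequence $\epsilon\to0$, the maximum of $G_\epsilon-\phi$ over a fixed neighborhood is attained at points $(x_\epsilon,t_\epsilon)\to(x_0,t_0)$. Write $x_\epsilon=\epsilon(k_\epsilon+\xi_\epsilon)$ with $k_\epsilon\in\Z^3$ and $\xi_\epsilon\to\xi\in[0,1]^3$. The functions
$$
u_\epsilon(y,s)=\epsilon^{-1}\big[G_\epsilon(\epsilon(k_\epsilon+y),t_\epsilon+\epsilon s)-G_\epsilon(x_\epsilon,t_\epsilon)\big]
$$
solve (\ref{ge}) and vanish at $(\xi_\epsilon,0)$. Locally uniformly, $u_\epsilon\le p\cdot(y-\xi)+\tau s+o(1)$.

Fix $T>0$ and let $\tilde G(y,s)=G(y,s+T)-p\cdot\xi-\tau T$, where $G$ is the solution with data $p\cdot y$. The upper half-relaxed limit of $\max\{u_\epsilon,\tilde G\}$ is a subsolution for $s>-T$, and it attains the same data as $\tilde G$ at $s=-T$. By Theorem \ref{theo:comp} it is at most $\tilde G$. At $(\xi,0)$ this gives $\tau+c(\xi,T)\le0$. Letting $T\to\infty$, we obtain $\tau+\Hb(p)\le0$. This proves (2).

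\step{3} Let $G_A$ be the planar solution for $AV$. By (\ref{transport}), $G_A(\Phi_{At}x,t)\le p\cdot x$. Hence
$$
\max c_A(\cdot,t)\ge \frac1t\max_x\ p\cdot(\Phi_{At}x-x),
$$
and $t\to\infty$ gives $\Hb_A(p)\ge A\sigma(p)$. On the other hand, $G_A(x,t/A)$ solves $u_t+A^{-1}F(D^2u,Du)+V\cdot Du=0$. As $A\to\infty$, it converges locally uniformly to $p\cdot\Phi_{-t}x$. Using the time $T/A$ in the infimum in (\ref{supinf}), we get
$$
\limsup_{A\to\infty}\frac{\Hb_A(p)}A\le\frac1T\max_x\ p\cdot(x-\Phi_{-T}x).
$$
Letting $T\to\infty$ proves (3).

\step{4} Let $p\ne0$ and $\int V\cdot p\ge0$, and suppose that $\Hb(p)\le0$. Since $\Hb(p)\ge\sigma(p)\ge\int V\cdot p$, all three numbers vanish. By Birkhoff's theorem, the drift $\lim_{t\to\infty}p\cdot\Phi_tx/t$ exists almost everywhere and has mean zero. It is at most $\sigma(p)=0$, so it vanishes almost everywhere.

We construct a stationary subsolution. The function $\mu(t)=\max_x(G(x,t)-p\cdot x)$ is $o(t)$. Maximizing $\mu(t)-|t-n|/j$ for large $n$, we find $t_j\ge j^2$ such that $\mu(t)\le\mu(t_j)+|t-t_j|/j$ for all $t\ge0$. Put
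$$
w_j(x)=\max_{t\ge0}\left[G(x,t)-\mu(t_j)-\frac2j\sqrt{1+(t-t_j)^2}\right].
$$
The function $w_j-p\cdot x$ is periodic and its maximum lies in $[-2/j,0]$. Where $w_j>p\cdot x-j$, the maximum in $t$ is attained at a positive time, so $w_j$ is a subsolution of $F+V\cdot Dw_j\le2/j$ there. Let $w$ be the upper half-relaxed limit of $w_j$, with the value $-\infty$ allowed. Then $w$ is a subsolution of $F+V\cdot Dw\le0$, and it does not increase along streamlines. Also $w-p\cdot x$ is periodic and nonpositive, and it vanishes at some point $x_0$.

We claim that $w\circ\Phi_s=w$ almost everywhere for each $s>0$. Otherwise, for some $N,\theta>0$, the periodic set
$$
E=\{x:\ w(x)-p\cdot x\ge-N,\ \ w(\Phi_sx)\le w(x)-\theta\}
$$
has positive measure. Almost every $x\in E$ returns to $E$ under iteration of $\Phi_s$ with positive frequency, and each return lowers $w$ by at least $\theta$. At the return times, $p\cdot\Phi_{ns}x\le w(\Phi_{ns}x)+N$. So $x$ has negative drift, which is a contradiction.

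Lemma \ref{lem:inv} now shows that $O=\{w<p\cdot x_0\}$ has mean curvature at least $1/d$. But $p\cdot(x-x_0)$ is an inner test function for $O$ at $x_0$, and its curvature is zero. This contradiction proves (4). \qed

\noindent{\bf Proof of Corollary \ref{cor:chaos}.} A nonempty invariant open set contains every dense streamline. So if a dense streamline exists, Lemma \ref{lem:tube} shows that there is no tube for any $d$. In an ergodic flow, almost every streamline is dense.

Bessa \cite{Be} proved that, on a closed connected manifold of dimension at least three, a residual subset of the $C^1$ divergence free fields generates topologically mixing flows. Such flows have dense orbits. The fields satisfying (\ref{ass}) form an open subset of this space for $\T^3$, and the last assertion follows. \qed

\section{Appendix}

\noindent{\bf Proof of Lemma \ref{lem:gap}.} Take $x_1=0$ and $\eta_0\le\rho/12$. Constants $C$ depend only on $\rho,d,M,L$. Suppose that $x_1$ and $x_2$ lie in different components $\Omega_1$ and $\Omega_2$. Since $F$ is geometric, $f=-1/U$ is a subsolution of
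$$
F(D^2f,Df)+V\cdot Df\le Mf^2\quad\text{in }\Omega_1\cup\Omega_2 .
$$
For $|x|<\rho/2$, let $g(x)=(1-4|x|^2/\rho^2)^{-2}$. Then $g\ge1$, $|Dg|\le Cg^{3/2}$ and $|D^2g|\le Cg^2$. Put $\varphi(x,z)=g(x)|x-z|$, and maximize
$$
f(x)+f(z)-\varphi(x,z)/\eta_0\qquad\text{over }x\in\Omega_1,\ |x|<\rho/2,\ z\in\Omega_2 .
$$
The value at $(x_1,x_2)$ is at least $-3$. Wherever the value is at least $-3$, we have $U(x),U(z)\ge1/3$, $\varphi\le3\eta_0$ and $|z|\le3\rho/4$. The sets $\Omega_i\cap\{U\ge1/3\}\cap\{|\cdot|\le3\rho/4\}$ are compact and disjoint. So $|x-z|$ is bounded below there, and $g(x)$ is bounded above. Hence the maximum is attained at an interior point $(x,z)$. With $r=|x-z|>0$ and $g=g(x)$, it satisfies
$$
rg\le3\eta_0,\qquad f(x)^2\le9,\qquad f(z)^2\le9 .
$$

Let $e=(x-z)/r$. The gradients of $\varphi$ are $q_1=ge+rDg$ and $q_2=-ge$. Since $r|Dg|/g\le Crg^{1/2}\le C\eta_0$, both are nonzero when $\eta_0$ is small. For the same reason, there are orthonormal bases $\xi_1,\xi_2$ of $q_1^\perp$ and $\zeta_1,\zeta_2$ of $q_2^\perp$ with $|\xi_i-\zeta_i|\le Crg^{1/2}$. Therefore
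$$
D^2\varphi\,(\xi_i,\zeta_i)\cdot(\xi_i,\zeta_i)\le\frac gr|\xi_i-\zeta_i|^2+2|Dg|\,|\xi_i-\zeta_i|+r|D^2g|\le Crg^2\le Cg\eta_0 .
$$
We also have
$$
V(x)\cdot q_1+V(z)\cdot q_2\ge-Lrg-Mr|Dg|\ge-Cg\eta_0 .
$$
By the theorem on sums \cite[Theorem 3.2]{CIL}, the closed superjets of $f$ at $x$ and $z$ contain $(q_1/\eta_0,X_1)$ and $(q_2/\eta_0,X_2)$ with $\mathrm{diag}(X_1,X_2)\le D^2\varphi/\eta_0+I$. Add the two viscosity inequalities and discard the positive parts:
$$
\frac{|q_1|+|q_2|}{\eta_0}\le18M+d\sum_{i=1}^2\big(X_1\xi_i\cdot\xi_i+X_2\zeta_i\cdot\zeta_i\big)-\frac{V(x)\cdot q_1+V(z)\cdot q_2}{\eta_0}\le Cg .
$$
Since $|q_2|=g$, this is impossible when $\eta_0$ is small. \qed

\noindent{\bf Proof of Lemma \ref{lem:inv}.} The closed set $K=\R^3\setminus O$ is backward invariant. Suppose that it is not invariant. We will find a region where $K$ has measure zero and ends downstream, and then contradict the Alexandrov--Bakelman--Pucci measure estimate (compare \cite{CC,Sa}).

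\step{1} There is $x\in K$ with $\Phi_hx\in O$. Choose $\rho<r_0$ with $\Psi_x(\overline B_\rho\times\{h\})\subset O$, and let $Q=\Psi_x(\overline B_\rho\times[-h,h])$. Then $Q\subset\Phi_{-2h}O$, so
\begin{equation}\label{null}
|K\cap Q|=0 .
\end{equation}
In flow box coordinates, $s-2h|y|^2/\rho^2$ is a $C^1$ function whose derivative along $V$ is $1$. It vanishes at $x$ and is at most $-h$ on $K\cap\partial Q$. Approximate it in $C^1$ by a smooth function $\psi$. Then $V\cdot D\psi>0$ on $Q$, and the maximum of $\psi$ over $K\cap Q$ is attained at an interior point $z_0$ of $Q$.

Take smooth coordinates $(\xi,\zeta)\in\R^2\times\R$ centered at $z_0$ with $\zeta=\psi-\psi(z_0)$. For small $r$, define on $\overline B_r$
$$
f(\xi)=\max\big(\{-r\}\cup\{\zeta\in[-r,r]:\ (\xi,\zeta)\in K\}\big).
$$
This function is upper semicontinuous, and $f\le0=f(0)$.

Suppose that a $C^2$ function $\varphi$ touches $f$ from above at a point of $B_r$ where $f>-r$, and that $|D\varphi|\le1$ and $D^2\varphi\le3I$ at this point. Then $\varphi(\xi)-\zeta$ is an inner test function for $O$. By (\ref{settest}), $\mathrm{tr}(aD^2\varphi)\ge-C$ for a symmetric matrix $a$ with $C^{-1}I\le a\le CI$. Hence, with a larger constant,
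\begin{equation}\label{hess}
D^2\varphi\ge-CI .
\end{equation}

\step{2} Let $S$ be the compact set of points that maximize $f(\xi)-|\xi-\xi_0|^2$ for some $\xi_0\in\overline B_{r/4}$. Comparing with $\xi=0$, we see that such points satisfy $|\xi-\xi_0|\le r/4$ and $f(\xi)\ge-r^2/16$. We claim that $|S|>0$.

Let $f^\lambda(\xi)=\max_{\xi'}\big(f(\xi')-|\xi-\xi'|^2/\lambda\big)$, and let $S^\lambda$ be the corresponding set for $f^\lambda$. The same bounds hold on $S^\lambda$. Since $f^\lambda$ is semiconvex, the map $\xi\mapsto\xi_0=\xi-\frac12Df^\lambda(\xi)$ is Lipschitz on $S^\lambda$, and its image contains $\overline B_{r/4}$. At almost every point of $S^\lambda$, $f^\lambda$ is twice differentiable and $D^2f^\lambda\le2I$. Its jet there is a superjet of $f$ at a nearby point where $f>-r$. So (\ref{hess}) gives $D^2f^\lambda\ge-CI$, and the area formula yields $|S^\lambda|\ge r^2/C$ for all small $\lambda$. As $\lambda\to0$, all limit points of the sets $S^\lambda$ belong to $S$. Hence $|S|\ge r^2/C$.

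\step{3} The maximizing property gives $|f(\xi)-f(\xi')|\le r|\xi-\xi'|$ for $\xi,\xi'\in S$. Also, $V(z_0)$ is transversal to $\{\zeta=0\}$. So for small $r$, the map $(\xi,s)\mapsto\Phi_{-s}(\xi,f(\xi))$ is bi-Lipschitz on $S\times[0,r]$. Its image lies in $K\cap Q$ and has positive measure, which contradicts (\ref{null}). Thus $O$ is invariant.

Finally, let $\phi$ be an inner test function at $z\in K$. The streamline through $z$ stays in $K$, so $\phi\ge0$ along it near $z$. Hence $V(z)\cdot D\phi(z)=0$. Now (\ref{settest}) says that $\dv(D\phi/|D\phi|)(z)\ge1/d$. \qed

\end{document}
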